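\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\liet}{\mathfrak{t}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Subquadratic diameter in semisimple groups]{Growth and subquadratic diameter in semisimple groups over $\mathbb{Z}/p\mathbb{Z}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected semisimple group over $\Z/p\Z$, such as $\SL_r$, and let $A$ be any set of generators of $G(\Z/p\Z)$. We prove that the Cayley graph of $A$ has diameter $\ll(\log p)^{1.855}$ and spectral gap $\gg(\log p)^{-1.71}$, with implied constants depending only on $\dim G$. No prime and no generating set is excluded. Thus, for groups of Lie type of bounded rank over prime fields, Babai's conjecture holds with an exponent smaller than $2$.

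Both bounds come from a product theorem in which a set is measured by the least degree $\delta$ of a hypersurface containing it. We show that $\delta(A\cdot A\cdot A)\gg\min(\delta(A)^{3/2},p)$.
\end{abstract}

\maketitle

\section{Introduction}

We now know which subsets of a linear group grow. Generating sets of finite simple groups of bounded rank always do \cite{helfgott, bgt, ps}. Gill and Helfgott \cite{gh} treated solvable subgroups of $\GL_r(\Z/p\Z)$ and, together with Pyber and Szab\'o, reduced the question for all subsets of $\GL_r(\Z/p\Z)$ to the nilpotent case. The same reduction has since been carried out over every field \cite{emps}.

Much less is known about how fast sets grow. The usual test is the diameter. Babai conjectured \cite{bs} that every connected Cayley graph of a non-abelian finite simple group $\Gamma$ has diameter $\ll(\log|\Gamma|)^{c}$, with $c$ absolute. The alternating groups force $c\geq2$, so $c=2$ is the strongest form the conjecture can take. The product theorems just quoted give an exponent that is large and increases with the rank.

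Our main result gives an exponent below $2$ in every fixed rank. Throughout, $p$ is a prime, $A_k$ is the set of products of at most $k$ elements of $A\cup A^{-1}$, and
\[\gamma=\frac{\log 2}{\log(3/2)}=1.7095\ldots,\qquad\text{so that}\qquad 1+\frac{\gamma}{2}=1.8547\ldots\]

\begin{thm}\label{t: main}
Let $G$ be a simply connected semisimple group of dimension $N$ over $\Z/p\Z$, and let $A$ generate $G(\Z/p\Z)$. Then $A_k=G(\Z/p\Z)$ for some
\[k\ll_N(\log p)^{1+\gamma/2}.\]
\end{thm}

The bound passes to quotients. Hence every connected Cayley graph of a finite simple group $\Gamma$ of Lie type and rank $r$ over a prime field, twisted or not, has diameter $\ll_r(\log|\Gamma|)^{1.855}$.

\subsection{Three further results}

Thm.~\ref{t: main} will follow from a bound on the spectral gap.

\begin{thm}\label{t: gap}
Let $G$ and $A$ be as in Thm.~\ref{t: main}. Let $v$ be a unit vector in a unitary representation of $G(\Z/p\Z)$ that has no non-zero invariant vector. Then
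\[\max_{a\in A}\|av-v\|^2\gg_N(\log p)^{-\gamma}.\]
In particular, the least non-zero eigenvalue of the combinatorial Laplacian of the Cayley graph is $\gg_N(\log p)^{-\gamma}$.
\end{thm}

This rests in turn on a product theorem. Let $G\subset\SL_r$ be a connected algebraic group and $A\subset G$ a finite set. The \emph{density} $\delta(A)$ is the least degree of a polynomial in the matrix entries that vanishes on $A$ but not on $G$.

\begin{thm}\label{t: density}
Let $G\subset\SL_r$ be a split semisimple group scheme over $\Z$, and let $K$ be an algebraically closed field of characteristic $p$. Then every finite set $A\subset G(K)$ satisfies
\[\delta(A\cdot A\cdot A)\gg_G\min\left(\delta(A)^{3/2},\,p\right).\]
\end{thm}

The term $p$ is needed, as $A=G(\Z/p\Z)$ shows. No comparable statement holds for cardinalities: if $A$ consists of a largest parabolic subgroup of $\SL_r(\Z/p\Z)$ and one more element, then $|A_3|\leq|A|^{1+O(1/r)}$.

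Finally, Thm.~\ref{t: main} extends to other finite fields, at a cost that depends only on their degree.

\begin{thm}\label{t: fields}
Let $\Gamma$ be a finite simple group of Lie type of rank $r$ over $\F_q$, where $q=p^n$, and let $A$ generate $\Gamma$. Then $A_k=\Gamma$ for some $k\ll_r n^{O_r(1)}(\log p)^{1+\gamma/2}$.
\end{thm}

\subsection{Methods and structure of the paper}

The proofs of Theorems \ref{t: main} to \ref{t: density} use the polynomial method. They need no earlier product theorem and no sum-product estimate.

Suppose that a polynomial of low degree vanishes at all products $gyh$ of elements of $A$. We regard $y$ as a parameter. In \S\ref{s: growth} we construct an auxiliary function $Q$, of degree $d$ in its first two arguments and of much smaller degree $e$ in the third, such that
\[Q(t,gth,g)=0\qquad\text{for all $g,h\in A$ and all $t\in G$.}\]
The third argument is there because differentiating $gth$ with respect to $t$ brings in the entries of $g$. In \S\ref{s: zero} we show that such a function can exist only if $de\gg\delta(A)^2$. Together these facts give the exponent $3/2$.

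The zero estimate of \S\ref{s: zero} must deal with subvarieties $Z\subset G\times G$ of unbounded degree. We need to know that, for generic $t$, the map $(g,h)\mapsto gth$ sees at least half of $Z$, and we need this at the level of degrees as well as dimensions. The difficulty is that two fibres of such maps never meet transversally in isolated points: if they meet, they share a coset of a centralizer. We get past this in \S\ref{s: mixed}, using the theory of Lorentzian polynomials \cite{bh} to make the contributions of two tori cancel. The more standard algebraic geometry that we need is in \S\ref{s: background}.

Iterating Thm.~\ref{t: density} on the sets $A_k$ would lead only to the exponent $1+\gamma=2.709\ldots$ In \S\ref{s: invariant} we iterate instead on the sets of elements that almost fix a given function. This yields the spectral gap, and the diameter depends only on its square root. Theorems \ref{t: main} and \ref{t: gap} are proved in \S\ref{s: proof}, and Thm.~\ref{t: fields} in \S\ref{s: fields}.

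\subsection{Generalizations}

\emph{Logarithmic diameter.} In bounded rank one expects more than Babai's conjecture: the spectral gap should be bounded below by a constant, and the diameter should be $\ll\log p$ (see \cite{bb}). We do not prove this.

\emph{Small characteristic and large rank.} The zero estimate needs degrees smaller than $p$, so Thm.~\ref{t: fields} says nothing new when $p$ is fixed. Our exponents do not depend on the rank, but our implied constants do, and we have not tracked them.

\subsection{Relation to the previous literature}

Helfgott \cite{helfgott} proved that $\SL_2(\Z/p\Z)$ has polylogarithmic diameter. Kowalski \cite{kowalski} obtained the explicit exponent $3323$, and the growth exponent $1/20$ of Rudnev and Shkredov \cite{rs} brings this below $23$. For untwisted classical groups of rank $r$, Bajpai, Dona and Helfgott \cite{bdh} obtained the exponent $O(r^2\log r)$.

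Far better bounds are known if exceptions are allowed. Bourgain and Gamburd \cite{bg} proved expansion in $\SL_2(\Z/p\Z)$ for generators of logarithmic girth. Breuillard and Gamburd \cite{brg} for $\SL_2$, and Becker and Breuillard \cite{bb} in bounded rank, proved expansion for all generating sets provided that $p$ avoids a sparse set of primes. Our results are weaker than theirs outside that set, but they hold for every prime.

The model for Thm.~\ref{t: density} is the Szemer\'edi--Trotter theorem, which gives $|A\cdot A+A|\gg\min(|A|^{3/2},p)$ for subsets of $\Z/p\Z$. It was recently proved over prime fields, by the polynomial method, by Lewko \cite{lewko} and by Miao and Xie \cite{mx}. We do not use their results, but they suggested our approach. The auxiliary function is in the tradition of Stepanov's method, and the use of derivatives as extra variables of low degree is also familiar from list decoding. Among our lemmas, Lem.~\ref{l: mult} is an argument of Hochster and Huneke \cite{hh}, and Lem.~\ref{l: weighted}(c) is a weighted form of an interpolation estimate of Chardin and Philippon \cite{cp}. In \S\ref{s: proof} we use escape from subvarieties as in \cite{emo}, high multiplicity of eigenvalues as in \cite{sx, bg}, and the relation between gap and diameter found by Alon and Milman \cite{am}.

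\section{Background from algebraic geometry}\label{s: background}

Until the end of \S\ref{s: invariant} we fix a split semisimple group scheme $G\subset\SL_r$ over $\Z$, of dimension $N$. We work over an algebraically closed field $K$ of characteristic $p$, and identify varieties with their $K$-points. Constants, the word ``bounded'' and the symbols $\ll$, $\gg$, $\asymp$ may depend on $G\subset\SL_r$, but not on $p$ or $K$. We assume that $p$ exceeds a suitable constant; Theorems \ref{t: main} to \ref{t: density} are trivial otherwise.

We add to the given representation of $G$ its dual. This changes $\delta$ by at most a bounded factor, and it makes $g\mapsto g^{-1}$ the restriction of a linear map on matrices.

\subsection{Density}

Let $R_m$ be the space of functions on $G$ given by polynomials of degree at most $m$. It is stable under translations and inversion.

\begin{lem}\label{l: chardin}\cite{chardin}
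Let $V$ be an irreducible affine variety of dimension $s$. The polynomials of degree at most $m$ restrict to a space of functions on $V$ of dimension at most $\deg V\cdot\binom{m+s}{s}$.
\end{lem}

Since some $N$ matrix entries are algebraically independent on $G$, we have $\dim R_m\asymp m^N$ for $m\geq1$. If $0\neq P\in R_D$ has zero set $V(P)\subset G$, then Lem.~\ref{l: chardin} and B\'ezout's theorem give
\begin{equation}\label{e: hyper}
\dim R_m|_{V(P)}\ll Dm^{N-1}.
\end{equation}

For $m\geq1$, we call $X\subset G$ an \emph{$m$-basis} if restriction is an isomorphism from $R_m$ to $K^X$. In that case $|X|\asymp m^N$, and $X^{-1}$ is also an $m$-basis. A set $A$ with $\delta(A)>m$ contains an $m$-basis; in particular $|A|\gg\delta(A)^N$.

\begin{lem}\label{l: subset}
Let $X$ be an $m$-basis and let $Y\subset X$ satisfy $|Y|\geq\eta|X|$. Then $\delta(Y)\gg\eta m$.
\end{lem}
\begin{proof}
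The map $R_m\to K^Y$ is onto, so $|Y|\ll\delta(Y)m^{N-1}$ by \eqref{e: hyper}.
\end{proof}

\begin{lem}\label{l: mult}
Suppose that $0\neq f\in R_k$ vanishes to order at least $e\geq1$ at every point of a finite set $Y\subset G$. Then $\delta(Y)\ll1+k/e$.
\end{lem}
\begin{proof}
The big cell of $G$ is isomorphic, by maps of bounded degree, to an open subset of $\A^N$, with coordinates $u_1,\dots,u_N$. Its complement lies in a hypersurface of bounded degree. Let $Y_0$ be the part of $Y$ in the big cell. Clearing denominators in $f$, we obtain a non-zero polynomial $\tilde f(u)$ of degree $k'\ll k$ that vanishes to order at least $e$ on $Y_0$.

Let $q\geq e$ be a power of $p$, and put $F=\tilde f^{\lceil Nq/e\rceil}$. As $K$ is perfect, there is a unique expression
\[F=\sum_{a\in\{0,\dots,q-1\}^N}u^aF_a(u)^q\]
with polynomials $F_a$. At $y\in Y_0$ the order of $F$ is at least $Nq$, so $F=\sum_i(u_i-y_i)^qF^{(i)}$ for some polynomials $F^{(i)}$. Expanding these in the same way gives $F_a=\sum_i(u_i-y_i)F^{(i)}_a$. Hence every $F_a$ vanishes on $Y_0$. Some $F_a$ is non-zero, and its degree is at most $2Nk'/e$. Pull it back to $G$, clear denominators, and multiply by an equation for the complement of the big cell.
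\end{proof}

\subsection{Weighted Hilbert functions}\label{s: weighted}

Let $V$ be an irreducible variety with morphisms $f_1,\dots,f_k$ to affine spaces, and let $\alpha_1+\dots+\alpha_k=\dim V$. Let $x'$ be a list consisting, for each $i$, of $\alpha_i$ general linear combinations of the coordinates of $f_i$. The \emph{mixed degree} of type $\alpha$ is $[K(V):K(x')]$ if $x'$ is algebraically independent, and $0$ otherwise. It equals the intersection number $\prod_iH_i^{\alpha_i}$ on any projective model of $V$ on which the $f_i$ extend to morphisms to projective spaces. Here $H_i$ is the pull-back by $f_i$ of the hyperplane at infinity.

Now let $n=3r^2$, and regard $\A^n$ as the space of triples of matrices $(t,z,g)$. Fix positive integers $d$ and $e$. For $W\subset\A^n$ irreducible of dimension $s$, let $\deg_jW$ be the mixed degree of type $(j,s-j)$ for the two maps $(t,z)$ and $g$, and put
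\[\vol W=\sum_{j=0}^sd^je^{s-j}\deg_jW.\]
Give the entries of $t$ and $z$ weight $1/d$, and those of $g$ weight $1/e$. Let $\cF_k$ be the span of the monomials of weight at most $k$. For an ideal $J$, put $h_J(k)=\dim\cF_k/(J\cap\cF_k)$; write $h_W$ when $J$ is the ideal of $W$.

The next lemma is the duality of Scheja and Storch \cite{ss}. We include a proof, since our complete intersections may have other components of positive dimension.

\begin{lem}\label{l: bezoutian}
Let $L$ be a field, and let $x_1,\dots,x_c$ be variables with positive weights. Let $Q_1,\dots,Q_c\in L[x_1,\dots,x_c]$ have weight at most $k$. Let $B$ be the product of the local rings of $L[x]/(Q_1,\dots,Q_c)$ at some of its isolated closed points. Then $B$ is spanned over $L$ by monomials of weight at most $ck$.
\end{lem}
\begin{proof}
We may assume that $L$ is algebraically closed. Using divided differences, write $Q_a(x)-Q_a(y)=\sum_bq_{ab}(x,y)(x_b-y_b)$. Put $\Theta=\det(q_{ab})$; its weight in $x$ is at most $ck$. By Cramer's rule, $(x_b-y_b)\Theta=0$ in $B\otimes B$ for every $b$. Hence the map $B^*\to B$ given by $\phi\mapsto(\mathrm{id}\otimes\phi)(\Theta)$ is $B$-linear.

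A simple submodule of $B^*$ is spanned by evaluation at one of our points $y$, and this functional is sent to $\Theta(x,y)$. Wiebe's lemma \cite{wiebe} states that, if a system of parameters of a regular local ring is expressed in terms of a regular system of parameters, then the determinant of the coefficients does not lie in the ideal generated by the first system. Thus $\Theta(x,y)\neq0$ in $B$. Our map is therefore injective, and so it is onto.
\end{proof}

\begin{lem}\label{l: weighted}
Let $J$ be an ideal of $K[\A^n]$ and $k$ a positive integer.
\begin{enumerate}
\item[(a)] $h_J(k)\leq k^nh_J(1)$.
\item[(b)] If $W\subset\A^n$ is irreducible, then $h_W(1)\ll\vol W$.
\item[(c)] Suppose that $J$ is generated by elements of $\cF_k$. For an irreducible component $W$ of $V(J)$, let $\mu_W$ be the length of $K[\A^n]/J$ at the generic point of $W$. Then $\sum_W\mu_W\vol W\ll_kh_J(1)$.
\end{enumerate}
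The implied constants do not depend on $d$ or $e$.
\end{lem}
\begin{proof}
(a) Choose a monomial order refining the weight. Then $h_J(k)$ counts the standard monomials of weight at most $k$. Dividing all exponents by $k$ and rounding down sends these to standard monomials of weight at most $1$, and is at most $k^n$-to-one.

(b) Embed $\A^n$ by the monomials of degree at most $d$ in $(t,z)$ and at most $e$ in $g$. The image of $W$ has degree $\sum_j\binom sjd^je^{s-j}\deg_jW$, where $s=\dim W$. Apply Lem.~\ref{l: chardin} with $m=1$.

(c) Fix $s$ and $j$, and consider the components $W$ of dimension $s$ with $\deg_jW\neq0$. Make general linear changes of coordinates in $(t,z)$ and in $g$. Let $x'$ consist of $j$ coordinates of the first kind and $s-j$ of the second, let $x''$ consist of the other $c=n-s$ coordinates, and put $L=K(x')$. Each $W$ gives an isolated closed point of $L[x'']/JL[x'']$, whose local ring has dimension $\mu_W\deg_jW$ over $L$. Let $B$ be the product of these local rings.

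The points remain isolated if we replace $J$ by the ideal generated by $c$ general elements of $J\cap\cF_k$. By Lem.~\ref{l: bezoutian}, then, $B$ has an $L$-basis consisting of monomials in $x''$ of weight at most $nk$. Multiply these by the monomials in $x'$ of weight at most $1$, of which there are $\gg d^je^{s-j}$. The products are linearly independent over $K$ modulo $J$. Hence
\[d^je^{s-j}\sum_W\mu_W\deg_jW\ll h_J(nk+1)\ll_kh_J(1),\]
by (a). Now sum over $s$ and $j$.
\end{proof}

\section{Mixed degrees}\label{s: mixed}

For a closed subvariety $Z\subset G\times G$, define
\[W(Z)=\{(t,gth,g):t\in G,\ (g,h)\in Z\}\subset\A^n.\]
Our aim in this section is the following result. It is here that we make essential use of semisimplicity.

\begin{prop}\label{p: mixed}
Let $Z\subset G\times G$ be irreducible of dimension $s$. Then $\deg_jW(Z)\gg\deg Z$ for some $j\geq N+s/2$. In particular, if $d\geq e$, then
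\[\vol W(Z)\gg d^N(de)^{s/2}\deg Z.\]
\end{prop}

We will use the work of Br\"and\'en and Huh in the following form.

\begin{lem}\label{l: lorentz}
Fix a finite set $\Phi$ and an integer $k\geq1$. Let $v\neq0$ be a limit of polynomials of the form $c\,(\sum_{f\in\Phi}w_fH_f)^k$ in variables $w_f$, where $c>0$ and the $H_f$ are nef divisors on an irreducible projective variety of dimension $k$ over an algebraically closed field. Let $\Sigma$ be the set of exponent vectors of the monomials of $v$. For $F\subset\Phi$, put
\[\rho(F)=\max_{\alpha\in\Sigma}\sum_{f\in F}\alpha_f.\]
Then $\rho$ is monotone and submodular: $\rho(F\cup F')+\rho(F\cap F')\leq\rho(F)+\rho(F')$. Moreover, given a chain of subsets of $\Phi$, a single $\alpha\in\Sigma$ attains the maximum for all of them.
\end{lem}
\begin{proof}
The polynomials in question are Lorentzian \cite[Thm.~4.6]{bh}. So is their limit, and hence $\Sigma$ is M-convex \cite[Thm.~2.25]{bh}. An M-convex set is the set of integer points of the base polytope of a submodular function, namely $\rho$; the last assertion is the greedy construction of the vertices of that polytope \cite[Ch.~4]{murota}.
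\end{proof}

\subsection{Six subgroups}

Let $G\times G$ act on $G$ by $(x,y)\cdot t=xty^{-1}$. The stabilizer of $t$ is $\Delta_t=\{(x,t^{-1}xt):x\in G\}$. Let $T$ be the standard maximal torus, let $\tau\in T$ lie outside the kernel of every root, and let $\sigma\in N_G(T)$ represent a Coxeter element of the Weyl group. Put
\begin{align*}
Y_1&=\Delta_1,& Y_2&=\{(x,x):x\in T\},& Y_3&=\Delta_\tau,\\
Y_4&=\Delta_\sigma,& Y_5&=\{(x,\sigma^{-1}x\sigma):x\in T\},& Y_6&=\Delta_{\tau\sigma}.
\end{align*}
Then $Y_2\subset Y_1\cap Y_3$ and $Y_5\subset Y_4\cap Y_6$.

\begin{lem}\label{l: six}
Let $\lieg=\Lie G$. Then
\[\Lie Y_1+\Lie Y_3+\Lie Y_5=\Lie Y_2+\Lie Y_4+\Lie Y_6=\lieg\oplus\lieg.\]
\end{lem}
\begin{proof}
By the choice of $\tau$, the space $\Lie Y_1+\Lie Y_3$ consists of the pairs $(\xi,\xi')$ for which $\xi-\xi'$ lies in the sum of the root spaces. The quotient is $\liet=\Lie T$, and the image of $\Lie Y_5$ in it is $(1-\sigma^{-1})\liet$. A Coxeter element fixes no non-zero cocharacter, so this is all of $\liet$ for large $p$. The second sum is treated in the same way, after conjugating the second factor by $\sigma$.
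\end{proof}

\subsection{Proof of Prop.~\ref{p: mixed}}

We replace $Z$ by its image under $(g,h)\mapsto(g,h^{-1})$. Thus $W(Z)$ now consists of the triples $(t,\ell\cdot t,g)$ with $t\in G$ and $\ell=(g,h)\in Z$. Suppose the result is false. Then there is a sequence of varieties $Z$, all of dimension $s$ but possibly over different fields, along which
\begin{equation}\label{e: contra}
\deg_jW(Z)/\deg Z\to0\qquad\text{for every }j\geq N+s/2.
\end{equation}

{\bf 1. An auxiliary variety.} Let $E=Z\times G\times Y_1\times\dots\times Y_6$, with coordinates $(\ell,b,y_1,\dots,y_6)$. Write $y=(y_1,\dots,y_6)$, and define $a=(a_1,a_2)\in G\times G$ by
\[\ell=a\,y_1y_2\cdots y_6\,(b,1).\]
For $I\subset\{1,\dots,6\}$, write $y^I$ for the collection of maps $y_i$ with $i\notin I$, and put $n_I=\sum_{i\notin I}\dim Y_i$. Thus $\dim E=s+N+n_\emptyset$.

Call $\{1,2\}$, $\{2,3\}$, $\{4,5\}$ and $\{5,6\}$ the \emph{blocks}. If $I=\{i,i+1\}$ is a block, then $y_iy_{i+1}$ fixes a point $t_0\in G$, equal to $1$, $\tau$, $\sigma$ or $\tau\sigma$ respectively. Put
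\[t_I=\bigl(y_{i+2}\cdots y_6(b,1)\bigr)^{-1}\cdot t_0,\qquad z_I=\ell\cdot t_I=(ay_1\cdots y_{i-1})\cdot t_0.\]
The first formula expresses $b$ in terms of $t_I$ and $y^I$. The second expresses $a_2$ in terms of $a_1$, $z_I$ and $y^I$. Both expressions are polynomials of bounded degree.

Let $\Phi$ be the list of maps $\ell$, $g$, $b$, $y_1,\dots,y_6$, $y$, $a$, $a_1$, together with the four maps $(t_I,z_I)$. Let $\overline E$ be the normalization of the closure of $E$ in the corresponding product of projective spaces, and let $H_f$ be the pull-back of the hyperplane at infinity by $f\in\Phi$. By B\'ezout's theorem, all mixed degrees of $E$ are $\ll\deg Z$. Passing to a subsequence, we may assume that $(\sum_fw_fH_f)^{\dim E}/\deg Z$ converges. The limit is non-zero, because $H_\ell^sH_b^NH_y^{n_\emptyset}\geq\deg Z$. Let $\Sigma$ and $\rho$ be as in Lem.~\ref{l: lorentz}. We may also assume that, for each $F\subset\Phi$, the dimension $\dim F$ of the joint image of the maps in $F$ is constant along the sequence.

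{\bf 2. Two properties of $\rho$.}
\begin{enumerate}
\item[(i)] $\rho(F)\leq\dim F$, with equality if $\ell\in F$.
\item[(ii)] If $f$ is given by polynomials of bounded degree in the members of $F$, then $\rho(F\cup\{f\})=\rho(F)$.
\end{enumerate}
The inequality in (i) is clear from the definition of mixed degrees. If $\ell\in F$, build a transcendence basis of $K(E)$ by using $\ell$ first, then the rest of $F$, then the rest of $\Phi$. This gives a non-zero mixed degree of a type $\alpha$ with $\alpha_\ell=s$ and $\sum_{f\in F}\alpha_f=\dim F$. Since $\alpha_\ell=s$, the tower law shows that this degree is a multiple of $\deg Z$. One such type occurs infinitely often along the sequence, and so lies in $\Sigma$.

In (ii) we may suppose that $f\notin F$. Comparing poles, we see that the divisor $C\sum_{f'\in F}H_{f'}-H_f$ is effective for some constant $C$. It therefore meets any product of nef divisors non-negatively. So if $\alpha\in\Sigma$ and $\alpha_f>0$, we can lower $\alpha_f$ by $1$ and raise some $\alpha_{f'}$, $f'\in F$, by $1$ without leaving $\Sigma$. Repeating this proves (ii).

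{\bf 3. The tori cancel.} Define
\[\nu(I)=\rho(a,b,y^I)-s-N-n_I.\]
Then $\nu$ is submodular, and $\nu(\emptyset)=0$ by (i) and (ii).

Let $I$ be $\{1,2,3,5\}$ or $\{2,4,5,6\}$. By Lem.~\ref{l: six}, for each fixed $\ell$, the map $(b,y)\mapsto(a,b,y^I)$ has surjective differential at the identity. Hence $\rho(\ell,a,b,y^I)=s+3N+n_I$ by (i). As $\rho(\ell)=s$, we obtain $\nu(I)\geq2N-s$. Submodularity now gives
\begin{align*}
2N-s&\leq\nu(1,2,3)+\nu(5)\leq\nu(1,2)+\nu(2,3)-\nu(2)+\nu(5),\\
2N-s&\leq\nu(4,5,6)+\nu(2)\leq\nu(4,5)+\nu(5,6)-\nu(5)+\nu(2).
\end{align*}
Adding these, we find a block $I$ with $\nu(I)\geq N-s/2$.

{\bf 4. Conclusion.} Write $\pi=(t_I,z_I)$ for this block. By Step 1, (i) and (ii),
\[\rho(a,b,y^I)\leq\rho(a_1,\pi,y^I)\leq N+\rho(\pi,y^I).\]
Thus $\rho(\pi,y^I)\geq n_I+N+s/2$. Apply submodularity to the sets $\{\pi,y_1,\dots,y_6\}$ and $\{\pi,\ell,b\}\cup y^I$. The second has rank $s+N+n_I$, and their union has rank $s+N+n_\emptyset$. Using (ii), we obtain
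\[\rho(\pi,y)\geq\rho(\pi,y^I)+n_\emptyset-n_I\geq n_\emptyset+N+s/2.\]
Write $\rho(\pi,y)=n_\emptyset+j$. We have $\rho(y)=n_\emptyset$, since $\rho(\ell,b)=s+N$ and $\rho(\ell,b,y)=\dim E$. We also have $\rho(y,\pi,g)=\dim E$, by (ii). Apply Lem.~\ref{l: lorentz} to the chain $\{y\}\subset\{y,\pi\}\subset\{y,\pi,g\}$. It gives $\alpha\in\Sigma$ with
\[\alpha_y=n_\emptyset,\qquad\alpha_\pi=j,\qquad\alpha_g=N+s-j.\]
But $(y,\pi,g)$ maps $E$ isomorphically onto $Y_1\times\dots\times Y_6\times W(Z)$. So the mixed degree of type $\alpha$ is $\deg(Y_1\times\dots\times Y_6)\deg_jW(Z)\ll\deg_jW(Z)$. Since $j\geq N+s/2$, this contradicts \eqref{e: contra}. \qed

\section{A zero estimate}\label{s: zero}

\begin{prop}\label{p: zero}
There is a constant $C_0$ with the following property. Let $X$ and $X'$ be $m$-bases, and let $\cL\subset X\times X'$ satisfy $|\cL|\geq\eta|X||X'|$, where $0<\eta\leq1$. Let $C_0\leq e\leq d\leq p/C_0$. Suppose that a non-zero $Q\in R_d\otimes R_d\otimes R_e$ satisfies
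\[Q(t,gth,g)=0\qquad\text{for all }t\in G\text{ and }(g,h)\in\cL.\]
Then $de\gg\eta^2m^2$.
\end{prop}

\begin{proof}
Put $u=m/\sqrt{de}$. We must show that $u\ll1/\eta$, so we may assume $u\geq1$. We use the notation of \S\ref{s: weighted}. For a point $\ell\in\cL$, the variety $W(\ell)$ is a copy of $G$. For $\cL'\subset\cL$, write $h(\cL')=h_{W(\cL')}(1)$.

Choose a non-empty $\cL'\subset\cL$ for which $\theta=|\cL'|/h(\cL')$ is maximal. Since $W(\cL)\subset G^3$, we have $h(\cL)\ll d^{2N}e^N$, and so
\begin{equation}\label{e: theta}
\theta\geq|\cL|/h(\cL)\gg\eta\,d^{-N}u^{2N}.
\end{equation}
Let $I$ be the ideal of $W(\cL')$, and let $J_i$ be the ideal generated by $I\cap\cF_i$. Fix a constant $i_0\geq2$ such that $G$ is defined by equations of degree at most $i_0$. We consider only $i$ with $i_0\leq i\leq i_0+2N$. For these, $V(J_i)$ is a proper closed subset of $G^3$, because $Q$ is represented by an element of $I\cap\cF_2$. As $h_{J_i}(1)=h(\cL')$, Lem.~\ref{l: weighted}(c) gives
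\begin{equation}\label{e: budget}
\sum_i\sum_W\mu_W\vol W\ll h(\cL'),
\end{equation}
where $W$ runs over the components of $V(J_i)$.

{\bf 1. Most points lie on components of bounded multiplicity.} By the maximality of $\theta$ and Lem.~\ref{l: weighted}(b), an irreducible variety $W$ contains $W(\ell)$ for at most $\theta h_W(1)\ll\theta\vol W$ points $\ell\in\cL'$. By \eqref{e: budget}, the components with $\mu_W>M$ account in this way for $\ll|\cL'|/M$ points. Fix a constant $M$ for which they account for at most half of $\cL'$, and call the remaining points \emph{good}. We take $C_0\geq2M$.

Let $\ell$ be good. The largest dimension of a component of $V(J_i)$ containing $W(\ell)$ lies between $N$ and $3N-1$, and does not increase with $i$. Hence, for some $i$, the sets $V(J_i)$ and $V(J_{i+1})$ have a common component $W\supset W(\ell)$. Its multiplicity in $J_i$ is at most $M$.

{\bf 2. This component has the form $W(Z)$.} Let $\fp$ be the ideal of $W$. For $\xi\in\lieg$, let $D_\xi$ be the derivation of $K[\A^n]$ given by
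\[D_\xi t=\xi t,\qquad D_\xi z=g\xi g^{-1}z,\qquad D_\xi g=0.\]
(Recall that $g^{-1}$ is linear in $g$.) In the coordinates $(t,g,h)$ on $G^3$, where $z=gth$, this is an invariant vector field on the first factor. Thus $D_\xi I\subset I$. Also $D_\xi$ raises weights by at most $2/e\leq1/M$. Hence, for $0\leq k\leq M$,
\[D_\xi^k(I\cap\cF_i)\subset I\cap\cF_{i+1}\subset\fp,\]
and Leibniz's rule gives $D_\xi^MJ_i\subset\fp$.

Take $f\in\fp$. Since the multiplicity is at most $M$, there is $f_0\notin\fp$ with $f_0f^M\in J_i$. Then
\[0\equiv D_\xi^M(f_0f^M)\equiv M!\,f_0\,(D_\xi f)^M\pmod\fp.\]
As $p>M$, we conclude that $D_\xi\fp\subset\fp$. So the ideal of $W$ in $G^3$ is stable under all vector fields on the first factor.

Now take $f\in I\cap\cF_i$, and restrict $t$ to the big cell; note that $W$ meets this open set, because it contains $W(\ell)$. After clearing denominators, $f(t,gth,g)$ is a polynomial of degree $\ll d$ in the coordinates of the big cell, whose coefficients are functions of $(g,h)$. If $C_0$ is large, this degree is less than $p$. All the partial derivatives of the polynomial vanish on $W$, and therefore so do all its coefficients. Let $Z$ be the closure of the image of $W$ under the map $(g,h)$. We have shown that $W\subset W(Z)\subset V(J_i)$. Since $W$ is a component, $W=W(Z)$; in particular $\dim Z\leq2N-1$.

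{\bf 3. Counting.} The good points are thus covered by irreducible varieties $Z$ of dimension at most $2N-1$ for which $W(Z)$ appears in \eqref{e: budget}. The space $R_m\otimes R_m$ maps onto $K^{X\times X'}$. So, by Lem.~\ref{l: chardin} and Prop.~\ref{p: mixed}, such a variety of dimension $s$ satisfies
\[|\cL'\cap Z|\ll m^s\deg Z\ll d^{-N}u^s\vol W(Z).\]
Summing, and using \eqref{e: budget}, we obtain $|\cL'|\ll d^{-N}u^{2N-1}h(\cL')$. Comparison with \eqref{e: theta} gives $u\ll1/\eta$.
\end{proof}

\section{Growth of density}\label{s: growth}

We prove Thm.~\ref{t: density} in a stronger form, in which only a proportion of the products need lie on the hypersurface.

\begin{prop}\label{p: growth}
Let $X_1$, $X_2$, $X_3$ be $m$-bases, let $0<\eta\leq1$, and let $0\neq P\in R_D$. Suppose that $P(gyh)=0$ for a proportion at least $\eta$ of the triples $(g,y,h)\in X_1\times X_2\times X_3$. Then
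\[D\gg\eta^{N+2}\min(m^{3/2},p).\]
\end{prop}

\begin{proof}
For $(g,h)\in X_1\times X_3$, put $Y_{g,h}=\{y\in X_2:P(gyh)=0\}$. Let $\cL$ be the set of pairs with $|Y_{g,h}|\geq\frac\eta2|X_2|$. Then $|\cL|\geq\frac\eta2|X_1||X_3|$. By Lem.~\ref{l: subset},
\begin{equation}\label{e: fibres}
D\geq\delta(Y_{g,h})\gg\eta m\qquad\text{for }(g,h)\in\cL.
\end{equation}
Let $C_1\geq C_0$ be a large constant, and let $C_2$ be large in terms of $C_1$. Put
\[d=\lceil C_2\eta^{-N}D\rceil,\qquad e=\left\lceil\frac{C_1d}{\eta m}\right\rceil.\]
By \eqref{e: fibres} we have $d\geq m$, and so $C_1\leq e\leq2C_1d/(\eta m)$. If $\eta m<2C_1$, the result follows from $D\geq1$. If $d>p/C_0$, then $D\gg\eta^Np$. We may therefore assume that $C_0\leq e\leq d\leq p/C_0$.

{\bf 1. The auxiliary function.} Let $\fm\subset K[G]$ be the ideal of the identity. Let $\partial$ run over a basis of the linear functionals on $K[G]/\fm^e$; this basis has at most $e^N$ elements. For $Q\in R_d\otimes R_d\otimes R_e$ and $y\in X_2$, define
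\[Q_{y,\partial}(z,g)=\partial\left(x\mapsto Q(xy,\,gxg^{-1}z,\,g)\right).\]
Write $gxg^{-1}z=z+g(x-1)g^{-1}z$ and expand. Only terms with fewer than $e$ factors from $x-1$ survive, and each such factor adds at most $2$ to the degree in $g$. Hence $Q_{y,\partial}\in R_d\otimes R_{3e}$.

We require every $Q_{y,\partial}$ to vanish on $V(P)\times G$. By \eqref{e: hyper}, the number of linear conditions that this imposes on $Q$ is at most a constant times
\[m^N\cdot e^N\cdot Dd^{N-1}e^N\leq\left(\frac{2C_1}{\eta}\right)^N\frac Dd\,d^{2N}e^N\leq\frac{(2C_1)^N}{C_2}\,d^{2N}e^N.\]
The space of all $Q$ has dimension $\gg d^{2N}e^N$, and neither of these two constants involves $C_1$ or $C_2$. So, for $C_2$ large, there is a solution $Q\neq0$.

{\bf 2. Extrapolation.} Fix $(g,h)\in\cL$, and put $f(t)=Q(t,gth,g)$, so that $f\in R_{2d}$. If $y\in Y_{g,h}$, then $z=gyh\in V(P)$ and $f(xy)=Q(xy,gxg^{-1}z,g)$. Thus $f$ vanishes to order at least $e$ at $y$. If $f$ were non-zero, Lem.~\ref{l: mult} would give
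\[\delta(Y_{g,h})\ll1+2d/e\leq3\eta m/C_1.\]
This contradicts \eqref{e: fibres} when $C_1$ is large. Hence $f=0$.

Prop.~\ref{p: zero} now applies, and gives $\eta^2m^2\ll de\ll d^2/(\eta m)$. So $d\gg(\eta m)^{3/2}$, and $D\gg\eta^Nd\gg\eta^{N+2}m^{3/2}$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{t: density}]
We may assume $\delta(A)\geq2$. Put $m=\delta(A)-1$, let $X_1=X_2=X_3$ be an $m$-basis in $A$, and apply Prop.~\ref{p: growth} with $\eta=1$.
\end{proof}

\section{Almost invariant functions}\label{s: invariant}

Let $f$ be a finitely supported non-negative function on $G(K)$ with $\|f\|_2=1$. The group acts on functions by left translation. Put
\[\varphi(g)=\langle gf,f\rangle,\qquad S(\lambda)=\{g:\varphi(g)\geq\exp(-\lambda)\}\quad(\lambda>0).\]
Then $0\leq\varphi\leq1$, $\varphi(g^{-1})=\varphi(g)$ and $\sum_g\varphi(g)=\|f\|_1^2$. The sets $S(\lambda)$ are finite, and increase with $\lambda$.

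\begin{lem}\label{l: step}
Let $0<\epsilon\leq1$ and $\lambda'=3(1+\epsilon)\lambda$. Then
\[\delta(S(\lambda'))\gg\bigl(\epsilon\exp(-3\lambda)\bigr)^{N+2}\min\left(\delta(S(\lambda))^{3/2},\,p\right).\]
\end{lem}
\begin{proof}
We may assume that $m=\delta(S(\lambda))-1\geq1$. Let $X\subset S(\lambda)$ be an $m$-basis, and let $\cT$ be the operator $\frac1{2|X|}\sum_{x\in X}(x+x^{-1})$. The inequality of Blakley and Roy \cite{br} states that $\langle\cT^3f,f\rangle\geq\langle\cT f,f\rangle^3$ for any non-negative symmetric matrix $\cT$ and non-negative unit vector $f$. It follows that, for some $X_1,X_2,X_3\in\{X,X^{-1}\}$, the mean of $\varphi(x_1x_2x_3)$ over $X_1\times X_2\times X_3$ is at least $\exp(-3\lambda)$.

Let $\eta$ be the proportion of these triples whose product lies in $S(\lambda')$. Then $\eta+(1-\eta)\exp(-\lambda')\geq\exp(-3\lambda)$, and so
\[\eta\geq\exp(-3\lambda)\,\frac{1-\exp(-3\epsilon\lambda)}{1-\exp(-3(1+\epsilon)\lambda)}\geq\exp(-3\lambda)\,\frac{\epsilon}{1+\epsilon},\]
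by the concavity of $1-\exp(-x)$. Apply Prop.~\ref{p: growth} to a function of least degree vanishing on $S(\lambda')$.
\end{proof}

\begin{prop}\label{p: invariant}
There are positive constants $D_0$ and $\kappa$ with the following property. Let $B\subset G(K)$ be a finite set with $\delta(B)\geq D_0$, and suppose that
\[\|bf-f\|_2^2\leq\kappa(\log p)^{-\gamma}\qquad\text{for all }b\in B.\]
Then $\|f\|_1^2\geq p^{N-1/4}$, provided that $p$ exceeds a constant.
\end{prop}
\begin{proof}
Let $\kappa\leq1$ and $\lambda_0=\kappa(\log p)^{-\gamma}$. For $b\in B$ we have $\varphi(b)\geq1-\lambda_0/2\geq\exp(-\lambda_0)$, so $B\subset S(\lambda_0)$. Define $\lambda_{k+1}=3(1+2^{-k})\lambda_k$; then $\lambda_k\leq5\cdot3^k\lambda_0$. Put $L_k=\log\delta(S(\lambda_k))$. By Lem.~\ref{l: step} there is a constant $C$, independent of $\kappa$ and $D_0$, such that
\begin{equation}\label{e: recursion}
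L_{k+1}\geq\min\left(\tfrac32L_k,\log p\right)-C(k+1+3^k\lambda_0).
\end{equation}

Let $l$ be the least integer with $(3/2)^l\geq\log p$. Since $(3/2)^\gamma=2$, we have $2^l\leq2(\log p)^\gamma$. Hence
\[2^l\lambda_0\leq2\kappa,\qquad3^l\lambda_0\leq3\kappa\log p,\]
and
\[\sum_{k=0}^{l-1}\left(\tfrac23\right)^{k+1}C(k+1+3^k\lambda_0)\leq C(6+2^l\lambda_0)\leq8C.\]
Take $D_0$ to be an integer with $\log D_0\geq8C+1$. Suppose that $\frac32L_k<\log p$ for all $k<l$. Then \eqref{e: recursion} gives $(2/3)^{l-1}L_{l-1}\geq L_0-8C\geq1$, and so $\frac32L_{l-1}\geq\log p$, a contradiction.

Thus $\frac32L_k\geq\log p$ for some $k<l$. By \eqref{e: recursion} again,
\[L_l\geq L_{k+1}\geq\log p-C(l+3\kappa\log p).\]
Now $l\ll\log\log p$ and $\lambda_l\leq15\kappa\log p$. Therefore
\[\|f\|_1^2\geq\exp(-\lambda_l)\,|S(\lambda_l)|\gg\exp(NL_l-\lambda_l)\geq p^{N-(3CN+15)\kappa}(\log p)^{-O(1)}.\]
It remains to choose $\kappa$ with $(3CN+15)\kappa\leq1/8$.
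\end{proof}

\section{The proof}\label{s: proof}

From now on $G$ is a simply connected semisimple group of dimension $N$ over a finite field $\F_q$ of characteristic $p$, and $\Gamma=G(\F_q)$. Over $K=\overline{\F}_p$ the group $G$ splits, and it belongs to one of finitely many types. We fix an embedding as in \S\ref{s: background} for each type, so that all constants depend only on $N$. We may assume that $p$ is large.

We use two standard facts. First, $|\Gamma|\asymp q^N$. Second, $\Gamma$ is a direct product of quasisimple groups of Lie type in characteristic $p$, so each of its non-trivial irreducible complex representations has dimension at least $(p-1)/2$ \cite{ls}.

\begin{lem}\label{l: escape}
Let $A$ generate $\Gamma$. There are $k_0\ll1$ and a set $B\subset A_{k_0}$ such that $1\in B=B^{-1}$, $|B|\ll1$ and $\delta(B)\geq D_0$.
\end{lem}
\begin{proof}
In the split group, $\Gamma$ is the set of fixed points of the composite of a diagram automorphism with the $q$-th power map. It is thus cut out by equations of degree $\ll q$. By B\'ezout's theorem, a non-zero element of $R_D$ has $\ll Dq^{N-1}$ zeros in $\Gamma$. Hence $\delta(\Gamma)\gg q$, and in particular $\delta(\Gamma)>D_0$.

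Let $I_k$ be the space of elements of $R_{D_0}$ vanishing on $A_k$. There is $k_0\leq\dim R_{D_0}$ with $I_{k_0}=I_{k_0+1}$. Then $I_{k_0}$ is stable under left translation by $A\cup A^{-1}$, so its elements vanish on $\Gamma$. Thus $I_{k_0}=0$, and $A_{k_0}$ contains a $D_0$-basis $X$. Take $B=X\cup X^{-1}\cup\{1\}$.
\end{proof}

For the rest of this section $q=p$. With $B$ as in Lem.~\ref{l: escape}, put
\[\cT=\frac12+\frac1{2|B|}\sum_{b\in B}b.\]
In any unitary representation, $\cT$ is self-adjoint with spectrum in $[0,1]$, and every unit vector $v$ satisfies
\begin{equation}\label{e: dirichlet}
1-\langle\cT v,v\rangle=\frac1{4|B|}\sum_{b\in B}\|bv-v\|^2.
\end{equation}

\begin{prop}\label{p: gap}
There is a constant $c>0$ such that, with $\vartheta=c(\log p)^{-\gamma}$, every eigenvalue of $\cT$ on the functions of mean zero on $\Gamma$ is at most $1-\vartheta$.
\end{prop}
\begin{proof}
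Suppose there is a larger eigenvalue. Its eigenspace is stable under right translation and contains no non-zero constant, so its dimension is at least $(p-1)/2$. Let $f_0$ be the characteristic function of $\{1\}$, and put
\[f_j=\cT^jf_0,\qquad a_j=\|f_j\|_2^2=\frac{\tr\cT^{2j}}{|\Gamma|},\qquad J=\left\lfloor\frac{\log p}{10\vartheta}\right\rfloor.\]
For $j\leq J$ we have $(1-\vartheta)^{2j}\geq\exp(-4\vartheta J)\geq p^{-2/5}$, and so $a_j\gg p^{3/5-N}$.

Since $a_0=1$ and $a_J\geq1/|\Gamma|$, there is $j<J$ with $a_{j+1}/a_j\geq|\Gamma|^{-1/J}\geq1-O(\vartheta)$. Put $f=f_j/\|f_j\|_2$. Then
\[\langle\cT f,f\rangle\geq\langle\cT^2f,f\rangle=a_{j+1}/a_j\geq1-O(\vartheta).\]
By \eqref{e: dirichlet}, $\|bf-f\|_2^2\ll\vartheta$ for all $b\in B$, with an implied constant independent of $c$. On the other hand, $\|f\|_1^2=1/a_j\ll p^{N-3/5}$. For $c$ small and $p$ large, this contradicts Prop.~\ref{p: invariant}.
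\end{proof}

\begin{proof}[Proof of Thm.~\ref{t: gap}]
Every non-trivial irreducible representation occurs among the functions of mean zero. Hence $\langle\cT v,v\rangle\leq1-\vartheta$, and \eqref{e: dirichlet} gives $b\in B$ with $\|bv-v\|^2\geq4\vartheta$. Since $b\in A_{k_0}$, the triangle inequality gives $a\in A$ with $\|av-v\|^2\geq4\vartheta/k_0^2$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{t: main}]
Let $T_k$ be the Chebyshev polynomial of degree $k$, and put
\[F(x)=T_k\left(\frac{x}{1-\vartheta}\right)\Big/\,T_k\left(\frac1{1-\vartheta}\right).\]
Then $F(1)=1$, and $|F|\leq2(1+\sqrt{2\vartheta})^{-k}$ on $[0,1-\vartheta]$. The latter bound is less than $1/|\Gamma|$ for some
\[k\ll\frac{\log|\Gamma|}{\sqrt\vartheta}\ll(\log p)^{1+\gamma/2}.\]
By Prop.~\ref{p: gap}, the function $F(\cT)f_0$ then differs from the constant $1/|\Gamma|$ by less than $1/|\Gamma|$ in $\ell^2$-norm. So it vanishes nowhere. But it is supported on $B_k\subset A_{kk_0}$, and hence $A_{kk_0}=\Gamma$.
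\end{proof}

\section{Theorem~\ref{t: fields}}\label{s: fields}

Over a larger field, Prop.~\ref{p: invariant} carries us as far as sets of size $p$. From there we use the product theorem of \cite{bgt, ps}: if $S$ generates a finite simple group of Lie type of rank $r$, then either $S_3$ is the whole group or $|S_3|\geq|S|^{1+\epsilon}$, where $\epsilon>0$ depends only on $r$.

\begin{lem}\label{l: ball}
Let $p$ be large, and let $A$ generate $G(\F_q)$. Then $|A_k|\geq p$ for some $k\ll(\log p)^{1+\gamma/2}$.
\end{lem}
\begin{proof}
Let $B$ be as in Lem.~\ref{l: escape}, and write $|x|$ for word length with respect to $B$. Put $l=\lceil4\kappa^{-1/2}(\log p)^{1+\gamma/2}\rceil$ and $\beta=(\log p)/l$. Suppose that $|B_l|<p$. Define $f(x)=\exp(-\beta|x|)-1/p$ for $x\in B_l$, and $f(x)=0$ otherwise. Then $f\geq0$, and $f$ is supported on $B_{l-1}$.

Let $b\in B$. The function $bf-f$ is supported on $B_l$, where it is bounded in absolute value by $2\beta\exp(-\beta|x|)=2\beta(f(x)+1/p)$. Since $\|f\|_2\geq1-1/p\geq p^{-1/2}$, we obtain
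\[\|bf-f\|_2\leq2\beta\left(\|f\|_2+p^{-1/2}\right)\leq4\beta\|f\|_2.\]
Now $16\beta^2\leq\kappa(\log p)^{-\gamma}$. By Cauchy--Schwarz and Prop.~\ref{p: invariant},
\[|B_l|\geq\|f\|_1^2/\|f\|_2^2\geq p^{N-1/4}>p,\]
a contradiction. Hence $|A_{lk_0}|\geq|B_l|\geq p$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{t: fields}]
We claim that $\log|A_k|\gg_r\log p$ for some $k\ll_r(\log p)^{1+\gamma/2}$. If $p$ is bounded in terms of $r$, take $k=1$. Otherwise the simple group $\Gamma$ is the quotient of a perfect group $G(\F_q)$, with $G$ as in \S\ref{s: proof}, by a central subgroup of order $\ll_r1$. The preimage of $A$ generates $G(\F_q)$, and the claim follows from Lem.~\ref{l: ball}.

We have $\log|\Gamma|\ll_rn\log p$. So, starting from $A_k$, we reach $\Gamma$ after $j\ll_r\log2n$ applications of the product theorem. Thus $A_{3^jk}=\Gamma$, and $3^j\ll_rn^{O_r(1)}$.
\end{proof}

\end{document}
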